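\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\nil}{\mathrm{Nil}_3}
\newcommand{\ekt}{\mathbb{E}(\kappa,\tau)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathbb{H}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cU}{{\mathcal U}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\begin{document}

\title[A maximum principle at infinity]{A maximum principle at infinity in $\nil$ \\ and stable ends in $\ekt$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
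We prove a maximum principle at infinity in the Heisenberg group $\nil$: two disjoint properly immersed minimal surfaces with compact boundaries remain disjoint after any small enough vertical translation of one of them. Nothing is assumed about their topology, curvature or growth. The proof rests on a parabolicity theorem for stable ends of constant mean curvature $H$ in $\ekt$ when $4H^2+\kappa\ge0$. This theorem also gives a Collin--Krust type uniqueness theorem for exterior graphs of mean curvature $\frac12$ in $\h^2\times\R$, and a lower bound for the Morse index of complete surfaces.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{maximum principle at infinity} says that two disjoint properly immersed minimal surfaces of $\R^3$ with compact boundaries are at a positive distance from each other. It was proved by Langevin and Rosenberg \cite{lar} for embedded surfaces of finite total curvature, and by Meeks and Rosenberg \cite{mr1} in general. Thus, when one surface is pushed towards the other, the first contact cannot take place at infinity. The general proof puts stable minimal surfaces between the two given ones, and uses Fischer-Colbrie's theorem \cite{fc} that a stable end has finite total curvature.

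Our purpose is to establish such a principle in the Heisenberg group $\nil$. This space belongs to the family $\ekt$ of simply connected homogeneous $3$-manifolds that fiber, with bundle curvature $\tau$, over the surface $\mathbb M^2(\kappa)$ of constant curvature $\kappa$; we have $\nil=\mathbb E(0,\frac12)$ and $\h^2\times\R=\mathbb E(-1,0)$. The fibers are the orbits of a unit Killing field $\xi$, whose flow $\Phi^s$ consists of the \emph{vertical translations}. An \emph{$H$-surface} is a connected two-sided immersed surface of constant mean curvature $H$. If $N$ is its unit normal, its \emph{angle function} is $\nu=\langle N,\xi\rangle$. It is \emph{stable} if the second variation is nonnegative on all functions compactly supported in its interior.

In $\nil$, Daniel and Hauswirth, and then Daniel, Meeks and Rosenberg, excluded a contact at infinity for two kinds of surfaces.

\begin{thm}[\cite{dh,dmr}] \label{halfspace}
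A properly immersed minimal surface without boundary in $\nil$ that lies on one side of a vertical plane is a parallel vertical plane. If it lies on one side of an entire minimal graph, it is a vertical translate of this graph.
\end{thm}

The Euclidean statement has to be modified in $\nil$, because an entire minimal graph and its vertical translates are at distance zero. We show that it holds when the distance is measured along the fibers.

\begin{thm} \label{main}
Let $\cS_1$ and $\cS_2$ be disjoint connected properly immersed minimal surfaces in $\nil$ with compact, possibly empty, boundaries. Then there is $\varepsilon>0$ such that $\Phi^s(\cS_1)\cap\cS_2=\emptyset$ whenever $|s|<\varepsilon$.
\end{thm}

In particular, if $\Phi^s(\cS_1)$ meets $\cS_2$ for some $s>0$, then there is a smallest such $s$, and the usual maximum principle applies at that moment.

The Euclidean proof breaks down because stable ends in $\nil$ can be large. Already, entire minimal graphs have infinite total curvature \cite{man}, and some are conformally hyperbolic. The next theorem says that stable ends are nevertheless parabolic for the weight $\nu^2$. Throughout, we leave aside the case $H=\tau=0$.

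\begin{thm} \label{ends}
Let $\Sigma$ be a complete noncompact stable $H$-surface in $\ekt$ with nonempty compact boundary, where $4H^2+\kappa\ge0$.
\begin{enumerate}
\item Every positive Jacobi function on $\Sigma$ is bounded below by a positive multiple of $|\nu|$.
\item There are compactly supported functions $\chi_n\colon\Sigma\to[0,1]$, with a common Lipschitz constant and equal to $1$ on any given compact set for large $n$, such that
$\int_\Sigma\nu^2|\nabla\chi_n|^2\to0$.
\end{enumerate}
\end{thm}

The proof in \cite{dmr} uses the uniqueness theorem of Collin and Krust \cite{ck}, extended to $\nil$ by Leandro and Rosenberg \cite{ler}, over the exterior of a disk. It is remarked there that no such theorem was available for $H=\frac12$ in $\h^2\times\R$; Mazet \cite{maz} later obtained the half-space theorem in that setting by other means. Theorem \ref{ends} supplies the missing statement.

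\begin{thm} \label{exterior}
Assume $4H^2+\kappa=0$. Let $\Omega\subset\mathbb M^2(\kappa)$ be the complement of an open disk, and let $u_1,u_2\in C^\infty(\Omega)$ define graphs in $\ekt$ of mean curvature $H$ for the upward normal. If $u_2-u_1$ is bounded below, then $\inf_\Omega(u_2-u_1)=\min_{\partial\Omega}(u_2-u_1)$.
\end{thm}

Theorem \ref{ends} also applies to surfaces without boundary.

\begin{cor} \label{index}
Let $\Sigma$ be a complete $H$-surface without boundary in $\ekt$, of finite Morse index $I$, where $4H^2+\kappa\ge0$. Then $\{\nu\neq0\}$ has at most $I+1$ components. If $I=0$, then $4H^2+\kappa=0$ and $\Sigma$ is a vertical cylinder or an entire graph. If $4H^2+\kappa>0$, then $\Sigma$ is compact.
\end{cor}

\begin{cor} \label{strong}
If both boundaries are empty in Theorem \ref{main}, then $\cS_1$ and $\cS_2$ are parallel vertical planes or vertical translates of one entire graph.
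\end{cor}

Corollary \ref{strong} and the case $I=0$ in $\nil$ are the statements conjectured in \cite{dmr} and \cite[Conjecture 15.28]{mpt}. Rosenberg \cite{ros} excluded complete stable surfaces when $3H^2+\kappa>\tau^2$. Manzano, P\'erez and Rodr\'\i guez \cite{mpr} improved this bound slightly, and treated the conformally parabolic stable surfaces in the whole range. We will use the following result, which builds on \cite{dh,mpr}.

\begin{thm}[\cite{mar}] \label{multigraph}
Assume $4H^2+\kappa\ge0$ and $(H,\tau)\neq(0,0)$. If a complete $H$-surface without boundary in $\ekt$ is transverse to $\xi$, then $4H^2+\kappa=0$ and the surface is an entire graph.
\end{thm}

\begin{rem}
Theorem \ref{exterior} fails for minimal graphs in $\h^2\times\R$, where $4H^2+\kappa<0$. We do not treat noncompact boundaries, as \cite{mr2} does in $\R^3$, and we do not prove that stable ends in $\nil$ have finite topology.
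\end{rem}

Here is a sketch of the arguments.
\begin{enumerate}
\item Let $u$ be a positive Jacobi function on a stable end. In $\R^3$, Fischer-Colbrie multiplies the metric by $u^2$ and obtains nonnegative curvature. We use $u$ instead to define a path of nonmetric connections on the unit tangent bundle, all with curvature of the same sign. An inequality of Milnor--Wood type then replaces the Gauss--Bonnet formula. It shows that $\int u^2|\nabla(\nu/u)|^2$ is finite, and Theorem \ref{ends} follows.
\item To prove Theorem \ref{main}, we replace one of the two surfaces by a stable end, as in \cite{hm,mr1}. Neither surface need be a graph. We apply the integral identity of Collin and Krust to all the short vertical segments joining them, and we show that the terms produced by the folds have a favorable sign.
\end{enumerate}

Section \ref{sec:ends} deals with stable ends and proves Theorem \ref{ends} and Corollary \ref{index}. The other statements are proved in Section \ref{sec:max}. The Appendix contains the proofs of two lemmas on connections.

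\section{Stable ends in $\ekt$} \label{sec:ends}

\subsection{The structure equations}

Let $\Sigma$ be an $H$-surface, $J$ the rotation by $\frac\pi2$ on $\Sigma$, and $X\wedge Y=\langle JX,Y\rangle$. We rescale the ambient metric so that $4(H^2+\tau^2)=1$, and we put $a=4H^2+\kappa\ge0$.

By \cite{dan}, the shape operator $A_0$ and the tangential part $T_0$ of $\xi$ satisfy $\nabla_XT_0=\nu(A_0-\tau J)X$ and $\rmd\nu(X)=-\langle(A_0-\tau J)X,T_0\rangle$, and the Gauss curvature is $K=\det A_0+\tau^2+(\kappa-4\tau^2)\nu^2$. As in the sister correspondence of \cite{dan}, let $R$ be the rotation such that $R(H-\tau J)=\frac12$, and set
$$A=R(A_0-\tau J),\qquad T=RT_0,\qquad t=|T|=\sqrt{1-\nu^2}.$$
Then $A$ is symmetric and
$$\tr A=1,\quad \nabla_XT=\nu AX,\quad\nabla\nu=-AT,\quad K=\det A+(a-1)\nu^2.$$
The Jacobi operator is $L=\Delta+V$, where
$$V=|A_0|^2+\mathrm{Ric}(N)=\nu^2-2\det A+at^2,$$
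and $L\nu=0$. We write $Q(f)=\int_\Sigma(|\nabla f|^2-Vf^2)$.

The analytic set $\{T=0\}$ has measure zero, since $\dv T=\nu$. Outside it we use the frame $e_1=T/t$, $e_2=Je_1$; the subscripts $1$ and $2$ on a vector denote its components. With $p=-Ae_1$ we have
$$\nabla\nu=tp,\qquad\nabla t=-\nu p,\qquad\det A=-|p|^2-p_1,$$
$$\langle\nabla_Xe_1,e_2\rangle=\Gamma\wedge X,\quad\text{where }\Gamma=\frac\nu t(p+e_1).$$
Given a positive solution $u$ of $Lu=0$, we define
$$q=\nabla\log u,\quad\eta=\nu q-\nabla\nu=-u\nabla\frac\nu u,\quad\zeta=tq+\nu p,\quad P=\frac{p+\nu^2e_1}t.$$
From $Lu=L\nu=0$ we get $\dv\eta=-\langle q,\eta\rangle$ and
\begin{equation} \label{div}
\begin{gathered}
\dv q=-V-|q|^2,\qquad\dv(\nu\eta)=-|\eta|^2,\qquad\dv(t\eta)=-\langle\zeta,\eta\rangle,\\
\dv P=-a\nu,\qquad\dv(\nu e_1)=P_1,\qquad\dv e_2=\nu p_2/t,\qquad\dv\Gamma=-K.
\end{gathered}
\end{equation}

\subsection{Connections on the unit tangent bundle}

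By a \emph{connection} we mean a locally Lipschitz map $B$ that assigns to each unit vector $E$ a tangent vector $B(E)$ at the same point, and that is affine in $E$. A unit field $E$ along a curve $\gamma$ is \emph{$B$-parallel} if
$$\langle\nabla_{\gamma'}E,JE\rangle+B(E)\wedge\gamma'=0.$$
Write $E=(\cos\beta)e_1+(\sin\beta)e_2$ and $Y=B+\Gamma$. The parallel fields are the curves tangent to the kernel of $\alpha=\rmd\beta+\langle JY,\cdot\rangle$. We call
$$\cC(B)=\dv Y+Y_\beta\wedge Y$$
the \emph{curvature} of $B$, where the divergence is taken at fixed $\beta$. It is defined almost everywhere. It is the density of $\alpha\wedge\rmd\alpha$, so any positive orthonormal frame can be used to compute it. Our sign convention gives $\cC(0)=-K$.

The next lemma is a version of the Milnor--Wood inequality \cite{wood,ehn}; see \cite{gir} for contact structures over closed surfaces. Its proof is recalled in the Appendix.

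\begin{lemma} \label{mw}
Let $D$ be a compact connected domain with smooth nonempty boundary in the interior of $\Sigma$. Let $B$ be a connection whose curvature is bounded above by a negative constant near $D$. Suppose that along each component $\gamma_i$ of $\partial D$, with the boundary orientation, there is a $B$-parallel field whose angle from the outward conormal increases by at most $2\pi k_i$ in one turn, where $k_i\in\mathbb Z$. Then $\sum_ik_i\ge-1$.
\end{lemma}

We use two families of connections. The first one is
$$B^w(E)=\tfrac56q+wE,\qquad w\ge\tfrac23.$$
We have $\cC(B^w)=-K-\frac56(V+|q|^2+w\langle q,E\rangle)-w^2$, and therefore
\begin{equation} \label{iso}
\cC(B^w)\le-\frac23\Big|p+\frac{e_1}2\Big|^2-\frac56\Big|q+\frac w2E\Big|^2+\frac13-\frac{t^2}6-\frac{19}{24}w^2\le-\frac{w^2}{24}.
\end{equation}

The second family $B_c$ depends on $c\in(0,\frac13]$. Put
$$C=\cos\beta,\quad S=\sin\beta,\quad\lambda_\pm=\tfrac12(1\pm C),\quad z=\langle E,T\rangle=tC,\quad y=\eta/c.$$
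Where $\nu\ge0$, we set $g=\max(\nu/3,\nu-2ct)$ and
\begin{equation} \label{Bc}
\begin{aligned}
B_c+\Gamma&=\lambda_+Y_++\lambda_-Y_-+2cSe_2,\\
Y_+&=P+cq+(\nu+2ct)y+2c(\nu+ct)e_1,\\
Y_-&=P+cq+gy-2c(g+ct)e_1.
\end{aligned}
\end{equation}
Where $\nu\le0$, we apply the same definition to $(-\nu,-T)$, which satisfies the same structure equations. The two definitions agree on $\{\nu=0\}$, where both give
$$B_c=cq+\langle E,T\rangle(2c^2T-\nabla\nu)+2c\langle E,JT\rangle JT.$$
On $\{\nu\ge3ct\}$ we have
$$B_c=\frac{\nabla\nu-(\nu+2cz)T}{1+\nu}+cq+(\nu+2cz)y+2c^2T+2cE,$$
which is smooth across $\{T=0\}$. Hence $B_c$ is a connection. Moreover
\begin{equation} \label{limit}
B_c=\frac{\nu\eta}c+O(1)\qquad\text{as }c\to0,
\end{equation}
uniformly on compact sets. The following inequality is proved in the Appendix.

\begin{lemma} \label{negative}
Assume that $A$ and $q$ are bounded, and let $c_0\in(0,\frac13)$. The curvatures of the connections $B_c$, $c_0\le c\le\frac13$, and $(1-s)B_{1/3}+sB^{2/3}$, $0\le s\le1$, are bounded above by a common negative constant.
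\end{lemma}

\subsection{Proof of Theorem \ref{ends}}

The interior of $\Sigma$ carries a positive Jacobi function \cite{fcs}. After removing a collar, we may assume that it is positive up to the boundary. Exhaust $\Sigma$ by compact connected smooth domains $\Omega_n\supset\partial\Sigma$, and solve $Lu_n=0$ in $\Omega_n$, with $u_n=1$ on $\partial\Sigma$ and $u_n=0$ on the rest of $\partial\Omega_n$. Any positive Jacobi function has a multiple that lies above all the $u_n$. So the $u_n$ increase to a positive Jacobi function $u$, and it suffices to prove (1) for $u$.

By the curvature estimate for stable $H$-surfaces \cite{rst}, $A$ is bounded, so $\Sigma$ has bounded geometry. The Harnack inequality and the Schauder estimates then show that $q=\nabla\log u$ is bounded.

\begin{claim} \label{flux}
Let $\Sigma'$ be a closed connected noncompact domain in the interior of $\Sigma$, with compact smooth boundary and inward conormal $\mathbf n$. Then $\int_{\partial\Sigma'}\nu\langle\eta,\mathbf n\rangle\ge0$.
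\end{claim}

\begin{proof}
Fix $c\in(0,\frac13)$. We define a path of connections $B(s)$, $c\le s<\frac{17}6$, as follows. It equals $B_s$ for $s\le\frac13$, it goes affinely from $B_{1/3}$ to $B^{2/3}$ for $\frac13\le s\le\frac43$, and it equals $B^w$ with $w=(\frac{17}6-s)^{-1}$ for $s\ge\frac43$. The derivative $\partial_sB(s)$ is bounded on the first two pieces and has norm $w^2$ on the third. By Lemma \ref{negative} and \eqref{iso}, there is a constant $\Lambda$, depending on $c$, such that
$$|\partial_sB(s)|\le-\Lambda\,\cC(B(s)).$$

Choose a compact connected smooth domain $D\subset\Sigma'$ whose boundary consists of $\partial\Sigma'$ and of a set $\partial_*D$ at distance more than $6\Lambda$ from $\partial\Sigma'$. Let $k$ be the geodesic curvature of $\partial D$. Choose $s_*\in(\frac43,\frac{17}6)$ so that the corresponding $w$ exceeds $|k|+|q|$ on $\partial_*D$. Put
$$s=\max\Big(c,\,s_*-\frac{\dist(\cdot,\partial_*D)}{2\Lambda}\Big),$$
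and let $B$ be the connection given at each point by $B(s)$. Locally, $B$ is a continuous selection among finitely many smooth expressions in the point, $E$ and $s$. So it can be differentiated almost everywhere by using the expression in force, and
$$\cC(B)=\cC(B(s))+\langle\partial_sB(s),\nabla s\rangle\le\tfrac12\cC(B(s)).$$
Thus Lemma \ref{mw} applies.

Along $\partial D$, the angle $\psi$ from the outward conormal $\mathbf n_D$ to a parallel field satisfies $\psi'=-k-\langle B,\mathbf n_D\rangle$. On $\partial_*D$ the right-hand side is negative when $\psi=0$. The solution starting at $0$ therefore stays nonpositive, and we can take $k_i=0$ on these curves. On $\partial\Sigma'$ we have $B=B_c$ and $\mathbf n_D=-\mathbf n$. By \eqref{limit}, we obtain
$$-1\le\frac1{2\pi c}\int_{\partial\Sigma'}\nu\langle\eta,\mathbf n\rangle+O(1),$$
where the last term is bounded independently of $c$ and $D$. We let $c\to0$.
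\end{proof}

We are ready to finish the argument.

\begin{proof}[Proof of Theorem \ref{ends}]
We may assume that all components of $\Sigma\setminus\Omega_n$ are unbounded. We integrate $\dv(\nu\eta)=-|\eta|^2$ over $\Omega_n$ and apply Claim \ref{flux} to these components. For $h=\nu/u$ this gives
$$\int_\Sigma u^2|\nabla h|^2=\int_\Sigma|\eta|^2\le\int_{\partial\Sigma}|\nu\eta|<\infty.$$

The functions $h$ and $\varphi_n=u_n/u$ solve $\dv(u^2\nabla\,\cdot\,)=0$. The $\varphi_n$, extended by $0$, converge to $1$ smoothly on compact sets. The integral $\int u^2|\nabla\varphi_n|^2$ is the flux of $u^2\nabla\varphi_n$ through $\partial\Sigma$, so it tends to $0$. Since $|h|\le1$ on $\partial\Sigma$, we can test the equation of $h$ with $\varphi_n\min((h-1)_+,1)$, and we get
$$\int_{\{1<h<2\}}\varphi_nu^2|\nabla h|^2\le\int_\Sigma u^2|\nabla h||\nabla\varphi_n|\longrightarrow0.$$
Hence $h\le1$, and in the same way $h\ge-1$. So $|\nu|\le u$, which proves (1).

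It remains to make the $\varphi_n$ uniformly Lipschitz. Cover $\Sigma$ by balls of a fixed small radius with bounded overlap, and take a subordinate partition of unity $(\rho_i)$ with bounded gradients. Let $\widetilde\varphi_n=\sum m_i\rho_i$, where $m_i$ is the mean of $\varphi_n$ on the $i$th ball. The gradients of the $\widetilde\varphi_n$ are uniformly bounded. Since $q$ is bounded, the Poincar\'e inequality gives $\int u^2|\nabla\widetilde\varphi_n|^2\le\mathrm{const}\int u^2|\nabla\varphi_n|^2$. The functions $\chi_n=\min(2\widetilde\varphi_n,1)$ satisfy (2).
\end{proof}

\subsection{Proof of Corollary \ref{index}}

The surface is stable outside a compact set \cite{fc}. Applying Theorem \ref{ends} to the unbounded components of the complement, we get functions $\chi_n$ as in (2) on all of $\Sigma$. We follow Courant's argument. Let $F$ be an $I$-dimensional space of test functions on which $Q$ is negative definite; then $Q\ge0$ on the $Q$-orthogonal space $F^\perp$.

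Suppose that $\nu$ has at least $I+2$ nodal domains. A nonzero combination $f$ of the restrictions of $\nu$ to $I+1$ of them is $Q$-orthogonal to $F$. For large $n$ we have $\chi_nf\in F^\perp$, and $Q(\chi_nf)=\int f^2|\nabla\chi_n|^2\to0$. By the Cauchy--Schwarz inequality, $f$ is $Q$-orthogonal to $F^\perp$ too, so $Lf=0$. As $f$ vanishes on an open set, this contradicts unique continuation.

If $I=0$, then $\nu$ does not change sign. By the maximum principle, either $\nu$ has no zero, and Theorem \ref{multigraph} applies, or $\nu\equiv0$. In the second case $\Sigma$ is a vertical cylinder with $K=0$ and $V=a$, which is stable only if $a=0$.

Finally, suppose that $\Sigma$ is noncompact, and move a divergent sequence of its points to a fixed point by isometries. By \cite{rst} and the Harnack inequality, a subsequence converges to a complete $H$-surface with a positive Jacobi function. This limit is stable, so $a=0$. \qed

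\section{The maximum principle at infinity} \label{sec:max}

\subsection{Comparison of two graphs}

Let $\pi$ be the projection onto $\mathbb M^2(\kappa)$. Consider two graphs of the same constant mean curvature over the same domain. Let $v$ be the height of the second above the first, and let $N$ and $N'$ be their upward normals, compared by vertical translation. Put
$$X=\pi_*(N-N'),\qquad\delta=|N-N'|.$$
Then $\dv X=0$ in the base. The horizontal lift of the gradient of $v$ is $N/\nu-N'/\nu'$, which gives the identity used in \cite{ck,ler}:
$$\rmd v(X)=\frac12\Big(\frac1\nu+\frac1{\nu'}\Big)\delta^2.$$
The lift of $\nu X$ to the first graph is $\nu(N-N')-\frac12\delta^2\xi$, and the area element of the base is $\nu$ times that of this graph. Let $\chi$ be a function on the first graph such that $\varepsilon|\nabla\chi|\le\frac12$, and let $f=(\varepsilon\chi-v)_+$. On $\{f>0\}$ we obtain
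\begin{equation} \label{pointwise}
\nu\,\rmd f(X)\le\varepsilon|\nabla\chi|\Big(\nu\delta+\frac{\delta^2}2\Big)-\frac{\delta^2}2\le2\varepsilon^2\nu^2|\nabla\chi|^2-\frac{\delta^2}8.
\end{equation}

\begin{proof}[Proof of Theorem \ref{exterior}]
If the statement fails, we may assume that $v=u_2-u_1$ satisfies $0=\inf v<\min_{\partial\Omega}v$. The graph of $u_1$ is complete and stable, so it carries the functions $\chi_n$ of Theorem \ref{ends}. Choose $0<\varepsilon<\min_{\partial\Omega}v$ with $\varepsilon|\nabla\chi_n|\le\frac12$. The function $f=(\varepsilon\chi_n-v)_+$ has compact support in the interior of $\Omega$, so $\rmd f(X)$ has integral zero. Letting $n\to\infty$ in \eqref{pointwise}, we find that $\delta=0$ on $\{v<\varepsilon\}$. Then $v$ is locally constant on this nonempty proper subset, which contradicts the connectedness of $\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

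We begin with the case where one of the surfaces is stable.

\begin{prop} \label{onestable}
Let $\Sigma$ and $\cS$ be disjoint connected properly immersed minimal surfaces in $\nil$ with compact boundaries. If $\Sigma$ is two-sided, stable and noncompact, and $\partial\Sigma\neq\emptyset$, then $\Phi^s(\Sigma)\cap\cS=\emptyset$ for all small $|s|$.
\end{prop}

Suppose that this is false. Since $\nil$ has isometries that reverse $\xi$, we may assume that $\Phi^{s_j}(\Sigma)$ meets $\cS$ for positive numbers $s_j\to0$. The intersection points diverge. Neither surface is part of a vertical plane, for it would then contain the short vertical segments joining the two surfaces.

The second fundamental form of $\Sigma$ is bounded. So there is $r>0$ such that the normal exponential map is a local diffeomorphism on $\cU=\Sigma\times(-r,r)$, and such that the projection $\cU\to\Sigma$ is $2$-Lipschitz for the induced metric. We pull back $\xi$ and $\cS$ to $\cU$. Inside $\cU$, the letter $\Sigma$ denotes only the zero section. Let $\chi_n$ be given by Theorem \ref{ends}. We fix $\varepsilon\in(0,r)$ so that
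$$\varepsilon|\nabla\chi_n|\le\tfrac12,\qquad10\varepsilon<\min\big(\dist(\partial\Sigma,\cS),\dist(\Sigma,\partial\cS)\big).$$

We call a \emph{gap} a vertical segment of $\cU$ of length $v<\varepsilon$ whose lower end lies on $\Sigma$, whose upper end lies on $\cS$, and whose interior meets neither. A gap is determined by its lower end $x$; we let $G\subset\Sigma$ be the set of these ends. Every vertical segment of $\nil$ of length less than $\varepsilon$ that goes up from $\Sigma$ to $\cS$ lifts to $\cU$, and the lift contains a gap.

Near the ends of almost every gap, $\Sigma$ and $\cS$ are graphs, so $X$ and $\delta$ are defined as above. We give the gap the weight $f=(\varepsilon\chi_n(x)-v)_+$.

\begin{claim} \label{folds}
We have $\int_G|\nu|\,\rmd f(X)\ge0$.
\end{claim}

\begin{proof}
Only compact interior pieces of the two surfaces are involved, and the surfaces are real analytic. We stratify their projections to $\R^2$ \cite{hardt}. This gives finitely many points and analytic arcs, such that over each complementary cell the pieces consist of finitely many analytic graphs, which are pairwise disjoint or equal. We call these graphs \emph{sheets}. They have finite area, so $\rmd f$ is integrable, and $X$ is bounded and divergence free. Hence the integral in the claim is a sum of integrals along the arcs.

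Let $\omega$ be a generic point of an arc. On each local branch of $\Sigma$ or $\cS$ above $\omega$, the map $\pi$ reads $(b_1,b_2)\mapsto(b_1,b_2^m)$ in suitable coordinates. Consider a sheet over one side of the arc, with upward normal $N$. Let $\sigma\in[-1,1]$ be the limit at $\omega$ of $-\langle\pi_*N,\mathbf n\rangle$, where $\mathbf n$ is the unit normal to the arc pointing out of that side. If $m$ is odd, the branch has one sheet on each side, and their values of $\sigma$ are opposite. If $m$ is even, it has two sheets on one side, with $\sigma=1$ for the lower one and $\sigma=-1$ for the upper one. Among sheets on one side with the same limit point, a lower one has a value of $\sigma$ at least as large.

A gap over one side converges to a vertical segment $[x,x']$ above $\omega$. It contributes $f\,(e+e')$ to the boundary integrand, where $e=-\sigma$ for its lower sheet and $e'=\sigma$ for its upper sheet. Call an endpoint \emph{shared} if sheets from both sides converge to it. The description above has two consequences.
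\begin{itemize}
\item At an endpoint that is not shared, $e$ (or $e'$) equals $1$.
\item At a shared endpoint, the values of $e$ (or $e'$) given by the extreme sheets on the two sides have a nonnegative sum.
\end{itemize}

So a gap can contribute negatively only if both its endpoints are shared. In that case, on the other side of the arc, there is a sheet of $\Sigma$ through $x$ and a sheet of $\cS$ through $x'$. Between them lies a gap, converging to some $[\bar x,\bar x']\subset[x,x']$. Its numbers satisfy $\bar e\ge-e$ and $\bar e'\ge-e'$, since an endpoint interior to $[x,x']$ is not shared.

If the two segments coincide, then $\bar f=f$ and the two contributions have a nonnegative sum. Otherwise $\bar e+\bar e'\ge0$. If $\bar x$ lies at height $l$ above $x$, then $\dist_\Sigma(x,\bar x)\le2l$, so $\varepsilon\chi_n(\bar x)\ge\varepsilon\chi_n(x)-l$. As $\bar v\le v-l$, we get $\bar f\ge f$, and the sum is again nonnegative. Distinct gaps on one side have disjoint interiors, so no gap is used twice in this pairing. The boundary integrand is therefore nonnegative.
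\end{proof}

\begin{proof}[Proof of Proposition \ref{onestable}]
By Claim \ref{folds} and \eqref{pointwise},
$$\int_{G\cap\{\chi_n=1\}}\delta^2\le16\varepsilon^2\int_\Sigma\nu^2|\nabla\chi_n|^2\longrightarrow0.$$
Hence $\delta=0$ almost everywhere on $G$.

Let $j$ be large. Near a common point, $\Phi^{s_j}(\Sigma)$ and $\cS$ either share an open piece or cross transversely somewhere. In both cases the set of pairs $(x,s)$ with $\Phi^s(x)\in\cS$ and $0<s<2s_j$ contains an analytic surface. Its projection to $\Sigma$ has discrete fibers, because a vertical segment contained in $\cS$ would extend in $\cS$ down to $x$. So the projection has interior points. It follows that there is an open family of gaps of length $v<2s_j$ between two sheets.

Since $\delta=0$, the length is a constant $v_j$ on a connected part of this family. The surface $\Phi^{v_j}(\Sigma)$ avoids $\partial\cS$, so it is contained in $\cS$ by analytic continuation. As $\cS$ is closed and $v_j\to0$, we get $\Sigma\subset\cS$, a contradiction.
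\end{proof}

The general case is reduced to this one by the barrier construction of \cite{hm,mr1}.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there are vertical segments $I_j$, with lengths tending to $0$, that join $\cS_1$ to $\cS_2$. They diverge, and we may assume that their interiors avoid both surfaces. Take a closed coordinate ball $O$ that meets both surfaces and contains their boundaries in its interior. The set $Z=\cS_1\cup\cS_2\cup O$ is connected.

A component $W$ of $\nil\setminus Z$ adjacent to both surfaces is adjacent to $O$. Otherwise the part of its boundary lying on $\cS_1$, pushed into $W$, would be a proper surface without boundary that some loop crosses exactly once. By analyticity, finitely many components are adjacent to $O$. So we may assume that one component $W$ contains the interiors of all the $I_j$.

Let $\overline W$ be the metric completion of $W$, and $\partial_iW$ the part of its boundary lying on $\cS_i$. Away from $O$, the boundary is piecewise minimal with interior angles at most $\pi$, so it is a barrier for the Plateau problem \cite{my}. Exhaust $\partial_1W$ by compact pieces, and minimize area in $\overline W$ among the chains mod $2$ homologous to each piece. Comparison with the boundaries of the intersections of $W$ with balls gives local area bounds. A subsequence therefore converges to a locally minimizing chain $M$ homologous to $\partial_1W$. Outside $O$, this chain is a proper two-sided stable minimal surface. By the maximum principle, each of its components there is disjoint from $\cS_i$ or contained in $\cS_i$.

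Let $O'$ be a larger ball whose boundary is transverse to $M$. A component of $M$ that misses $O'$ is a properly embedded surface without boundary, and it is disjoint from $Z$. It bounds a region of $W$, so we may discard it. What is left of $M$ is still homologous to $\partial_1W$, and so it meets $I_j$ for all large $j$. Outside the interior of $O'$ it has finitely many components, each with nonempty compact boundary. One of them, $\Sigma$, meets infinitely many $I_j$. It is disjoint from at least one of $\cS_1$ and $\cS_2$, and this contradicts Proposition \ref{onestable}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strong}]
We carry out the same minimization with $O=\emptyset$, in any component $W$ adjacent to both surfaces. The minimizers meet a fixed arc joining $\partial_1W$ to $\partial_2W$, so the limit is not empty. It contains a complete stable minimal surface crossed by neither $\cS_1$ nor $\cS_2$. This is a vertical plane or an entire graph by Corollary \ref{index}, and Theorem \ref{halfspace} applies.
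\end{proof}

\section{Appendix}

\subsection{Proof of Lemma \ref{mw}}

By mollification we may assume that $B$ is smooth and $\cC(B)<0$. Fix an orthonormal frame on $D$. Parallel transport acts on the angle $\beta$ by increasing homeomorphisms of $\R$ that commute with the translation by $2\pi$.

We first show that transport around a disk does not decrease $\beta$. Sweep out the disk by based loops $\theta\mapsto\gamma(r,\theta)$, starting from the constant loop, with nonnegative Jacobian. Write $\alpha=\rmd\beta+U\rmd r+U'\rmd\theta$, and let $\beta(r,\theta)$ solve $\beta_\theta=-U'$ with a fixed initial value. The function $\omega=\beta_r+U$ vanishes at $\theta=0$ and satisfies
$$\omega_\theta+U'_\beta\,\omega=-\cC(B)\operatorname{Jac}\gamma\ge0.$$
So $\omega\ge0$. At the end of the loops $U=0$, and thus $\beta_r\ge0$.

Say that a homeomorphism $F$ has \emph{type} $k\in\mathbb Z$ if $F(\beta)\le\beta+2\pi k$ for some $\beta$. This property is invariant under conjugation, and it implies $F(\beta)<\beta+2\pi(k+1)$ for all $\beta$. So a product of maps of types $k$ and $k'$ has type $k+k'+1$.

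Every commutator $[F,F']$ has type $1$. Indeed, if $F-\mathrm{id}$ takes a value $2\pi k$ with $k\in\mathbb Z$, then $F$ and $F^{-1}$ have types $k$ and $-k$. If not, $F-\mathrm{id}$ stays between two consecutive multiples of $2\pi$, and the same bounds hold for the conjugates of $F$.

Let $D$ have genus $\mathbf g$ and $\mathbf b$ boundary curves. The transport along $\gamma_i$ has type $k_i+l_i$, where $l_i$ is the winding number of the conormal in our frame, and $\sum l_i=2-2\mathbf g-\mathbf b$. Cut $D$ open to a disk. The transport around this disk is a product of $\mathbf g$ commutators and of conjugates of the $\mathbf b$ boundary transports. So it has type
$$\mathbf g+\sum(k_i+l_i)+(\mathbf g+\mathbf b-1)=\sum k_i+1.$$
This number is nonnegative by the first step. \qed

\subsection{Proof of Lemma \ref{negative}}

By symmetry we assume $\nu\ge0$. In each of the closed regions $\nu\ge3ct$ and $\nu\le3ct$, the curvatures computed below are continuous functions of $c,s,\nu,\beta,p,q$. By compactness, it suffices to show that they are negative for all $p,q\in\R^2$.

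From \eqref{Bc} we get
\begin{align*}
\cC(B_c)={}&\lambda_+\big(\dv Y_+-2c\langle Y_+,e_1\rangle\big)+\lambda_-\big(\dv Y_-+2c\langle Y_-,e_1\rangle\big)\\
&+\frac S2\Big(Y_-\wedge Y_++\frac{4c\nu p_2}t\Big).
\end{align*}
Using \eqref{div} in each of the three terms, we write this as
$$\cC(B_c)=-a(\nu+ct^2)-c\Psi,\qquad\Psi=\lambda_+\Psi_++\lambda_-\Psi_--S\Theta.$$
When $\nu\ge3ct$, we find
\begin{equation} \label{psi}
\begin{aligned}
\Psi_\pm={}&|q|^2+2|p|^2+2p_1+\nu^2+|y|^2+4cty_1+2c\nu\\
&\pm\big(2\langle\zeta,y\rangle+2cq_1+2\nu y_1+4c^2t\big),\\
\Theta={}&2(p+ctq)\wedge y+4c^2t^2y_2-2c\nu q_2.
\end{aligned}
\end{equation}
The formula for $\Psi_+$ holds for all $\nu\ge0$.

\begin{claim}
If $\nu\ge3ct$, then $\Psi>0$.
\end{claim}

\begin{proof}
Here $c\le\min(\frac13,\frac\nu{3t})\le\frac{\sqrt2}3\nu<0.48\,\nu$. Substituting $p=\nu\zeta-cty$ and $q=t\zeta+c\nu y$ in \eqref{psi} gives
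\begin{align*}
\Psi={}&|\zeta+Z|^2+|\nu\zeta+Z'|^2+2cSky_2\\
&+c^2(1-t^4S^2)|y|^2+2c^2\nu Cy_1+2c\nu(1-z)+c^2(4z-t^2),
\end{align*}
where
$$Z=Cy+ct^2SJy+(\nu+cz)e_1,\qquad Z'=-cty+SJy+ctSe_2,$$
$$k=t^2(\nu-c(1-z))+c\nu^2.$$
Since $1-t^4S^2\ge C^2$, the second line is at least
$$G=2c\nu(1-z)+c^2(4z-1).$$
The two squares add up to at least $|U|^2/(1+\nu^2)$, where
$$U=\nu Z-Z'=(m-\widetilde SJ)y+\nu(\nu+cz)e_1-ctSe_2,$$
with $m=\nu C+ct$ and $\widetilde S=(1-c\nu t^2)S$. Put $d^2=m^2+\widetilde S^2>0$. Then
$$d^2y_2=\widetilde SU_1+mU_2-S\big(\nu^2-c^2t^2-c\nu^2t^2(\nu+cz)\big),$$
so $Sy_2\ge-|S||U|/d-S^2\nu^2/d^2$.

Let $\gamma=t^2+c\nu\le1-\nu^2/2$. We have $0\le k\le\nu\gamma$, and hence $ck(1+\nu^2)\le0.48\cdot\frac98\nu^2=0.54\,\nu^2$. Minimizing over $|U|$, we obtain
$$\Psi\ge G-\frac{ckS^2}{d^2}\big(2\nu^2+ck(1+\nu^2)\big)\ge G-2.54\,c\nu\,\frac{\gamma\nu^2S^2}{d^2}.$$
Note that $\widetilde S^2\ge\frac34S^2$, because $c\nu t^2<0.13$.

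Suppose first that $z\le\frac14$. Then $G\ge\frac32c\nu$, while $\gamma\nu^2\le\frac76\nu^2-\frac56\nu^4\le\frac{49}{120}$. Since $2.54\cdot\frac43\cdot\frac{49}{120}<\frac32$, we get $\Psi>0$.

Suppose now that $z\ge\frac14$, and put $\ell=1-z^2=\nu^2+t^2S^2=S^2+\nu^2C^2$. Then $d^2\ge\frac34\ell$ and
$$\frac{\gamma\nu^2S^2}\ell\le\nu^2-\Big(\frac1\ell-0.48\Big)\nu^4\le\frac{1-z^2}{2.08+1.92z^2}.$$
As $G\ge2c\nu(1-z)$, it is enough to have $3.4(1+z)<2(2.08+1.92z^2)$. This holds because $3.84z^2-3.4z+0.76$ has negative discriminant.
\end{proof}

\begin{claim}
If $0\le\nu\le3ct$, then $\Psi>0$.
\end{claim}

\begin{proof}
Write $\nu=3ctx$ with $0\le x\le1$. Then $\nu\le xt$ and $t^2\ge(1+x^2)^{-1}\ge\frac12$. Put $\ell=1-\frac2{3t}\ge0$ and $b=(1+3x)(3x^2-2)$. Now $g=\nu/3$, and \eqref{div} gives
\begin{align*}
\Psi_-&=|q-ce_1|^2+\tfrac13|y-\nu e_1|^2+2|p|^2+2\ell p_1+c^2G_-,\\
\Theta&=t(1+x)(3x+t)\,p\wedge q+c^2t(3xt^2b-2-4x)q_2+c(2x-2-t^3b)p_2,
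\end{align*}
where $G_-=4t-1+10xt-12x^2t+6x^2t^2$. We complete the squares in $q$:
\begin{align*}
\Psi_+&=M_+|q-q_+|^2+(1+M_+^{-1})|p|^2+c^2G_+,\\
\Psi_-&=M_-|q-q_-|^2+(2+\varpi)|p|^2+2\ell p_1+c^2G_-,\\
\Theta&=v_+\wedge(q-q_+)+v_-\wedge(q-q_-)+c\mu p_2.
\end{align*}
Here, with $m=(2+3x)t^2-1$,
\begin{gather*}
M_+=\nu^2+(1+3x)^2t^2,\qquad M_-=1+3x^2t^2,\\
q_+=-ce_1+\frac{mp}{cM_+},\qquad q_-=ce_1+\frac{xt^2p}{cM_-},\\
G_+=4t-1+6xt(1-t),\qquad\varpi=\frac{t^2}{3c^2M_-}=\frac{t^2}{3c^2+\nu^2},\\
v_+=t\big(x+3x^2+t(1+x)\big)p+c^2tx(3t^2b-4)e_1,\qquad v_-=2t(xp-c^2e_1),\\
\mu=2x-2+t^2(1+x)+t(2-x)-\frac{2xt^3}{M_-}-t\,\frac{4xm+\nu^2(2-3x^2)}{M_+}.\end{gather*}
Write $v_+/\sqrt{M_+}=d_1p+cd_0e_1$. Since $S^2=4\lambda_+\lambda_-$, we get
\begin{equation} \label{inner}
\Psi\ge\lambda_+F_++\lambda_-(2+\varpi-d_1^2)p_2^2-Sc\mu p_2+\lambda_-F_-,
\end{equation}
where
\begin{align*}
F_+&=|p|^2-|v_-|^2/M_-+c^2G_+,\\
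F_-&=(2+\varpi)p_1^2+2\ell p_1+c^2G_--(d_1p_1+cd_0)^2.
\end{align*}
The right-hand side of \eqref{inner} is positive by the following four estimates.

\smallskip
(i) $F_+>2c^2$. We have $1-x^2t^2=t^2(9c^2x^2+1-x^2)\ge9c^2t^2$. So the minimum over $p$ of the first two terms of $F_+$ is $-4c^4t^2/(1-x^2t^2)\ge-\frac49c^2$. Also $G_+\ge3-(1-t)(4-6\nu)>2.7$, because $1-t\le\nu^2$.

\smallskip
(ii) $2+\varpi-d_1^2\ge2t^4$. We have
\begin{equation} \label{d1}
\varpi\ge\frac{3t^2}{4-3t^2}\ge\frac94t^4,\qquad0<d_1\le x+t\,\frac{1+x}{1+3x}\le1+\frac t2,
\end{equation}
the last step by convexity in $x$. It remains to note that
$$2+\tfrac14t^4-(1+\tfrac t2)^2=(1-t)\big(1-\tfrac14t^2(1+t)\big)\ge0.$$

\smallskip
(iii) $|\mu|\le2t^2$. We have $\frac25xt\le2xt^3/M_-\le t^2$. Using $(9+3x)t^2\ge\frac{28}5$ and $1\le M_+\le1+15xt^2$, we also have
$$\tfrac35xM_+\le x\big((9+12x)t^2-5\big)\le4xm+\nu^2(2-3x^2)\le(1+\nu^2)M_+.$$
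Hence $\mu\le x(2-2t+t^2)+t^2+2t-2\le2t^2$, and
$$\mu\ge x(2-t+t^2)+t^3-2\ge\tfrac74\nu^2+t^3-2\ge-2t^2.$$

\smallskip
(iv) $F_->0$. Since $3\ell\le t^2$, we have $2\ell|p_1|\le\frac32\ell\varpi p_1^2+\frac23c^2M_-$. By \eqref{d1} and $t^3(2-t)\ge2t-1$, it follows that
$$F_-\ge\varpi'p_1^2+c^2G'-(d_1p_1+cd_0)^2,$$
$$\varpi'=\tfrac78+\tfrac94t,\qquad G'=4t-\tfrac53+10xt-12x^2t+4x^2t^2.$$
By the Cauchy--Schwarz inequality, we only need $G'>0$ and $d_1^2/\varpi'+d_0^2/G'<1$. Observe that
$$|d_0|\le\Big|\nu t(2-3x^2)+\frac{4cx}{1+3x}\Big|,\qquad\nu t\le\min(x,\tfrac12).$$

If $x\le\frac23$, then $t>0.83$, $\varpi'>2.7$, $d_1\le\frac{11}9$ and $|d_0|\le x(2-3x^2)+\frac13<1$. Since $t(1+x)\ge t+\nu\ge1$, we have $G'\ge\frac73+xt(6-12x+4xt)\ge\frac73$. So the sum is less than $0.56+0.43$.

If $x\ge\frac23$, then $|d_0|\le\frac{17}{27}$. The function $G'$ increases with $t$ and is concave in $x$, which gives $G'\ge\sqrt2+\frac13$. Finally $(1+\frac t2)^2\le\frac34\varpi'$, as one checks at $t=1/\sqrt2$ and $t=1$. So the sum is less than $0.75+0.23$.
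\end{proof}

We have shown that $\cC(B_c)<0$. Now let $c=\frac13$ and $D=B_{1/3}-B^{2/3}$. We have
$$\cC\big((1-s)B_{1/3}+sB^{2/3}\big)=(1-s)\cC(B_{1/3})+s\,\cC(B^{2/3})-s(1-s)D_\beta\wedge D.$$
The next claim therefore completes the proof of Lemma \ref{negative}.

\begin{claim}
We have $|D_\beta\wedge D|\le-\cC(B^{2/3})$.
\end{claim}

\begin{proof}
Put $p'=p+\frac12e_1$, $q'=q+\frac13E$, $\rho=t/(1+\nu)$ and $x=\min(\nu/t,1)$, so that $g=\nu-\frac23tx$. By \eqref{iso},
$$-\cC(B^{2/3})\ge\tfrac23|p'|^2+\tfrac56|q'|^2+R_0,\qquad R_0=\tfrac1{54}+\tfrac16t^2.$$
By \eqref{Bc}, $D=\lambda_+D_++\lambda_-D_-$, where
$$D_-=\rho p'-\tfrac12q+3g\eta+n_0e_1,\qquad D_+-D_-=2t\big((1+x)\eta-m_0e_1\big),$$
$$n_0=\tfrac23-\rho(\nu+\tfrac12)-\tfrac23g-\tfrac29t,\qquad m_0=\tfrac29(3\rho+x-1).$$
Hence
$$D_\beta\wedge D=\tfrac12S\,D_-\wedge D_+=S(-b_0\,p'\wedge q-b_1p_2+b_2q_2),$$
where
$$b_0=\tfrac12(1+x)(1-\nu)^2,\qquad b_1=tn+(1-\nu)m,\qquad b_2=\nu n+\tfrac12tm,$$
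$$n=t\big((1+x)n_0+3gm_0\big),\qquad m=\tfrac12t(1+x)-m_0.$$
We use $|q|\le|q'|+\frac13$ and $2|p'||q'|\le|p'|^2+|q'|^2$. Since $b_0\le\frac12$, as we see below, it suffices to prove that
$$R_1:=\frac{(|b_1|+b_0/3)^2}{8/3-2b_0}+\frac{b_2^2}{10/3-2b_0}+\frac{|b_2|}3\le R_0.$$

If $\nu\ge t$, then $b_0=\rho^2t^2\le0.18\,t^2$, and
$$b_1=t^3\Big(\frac49-\frac2{3(1+\nu)^2}\Big),\qquad b_2=t^2\Big(\frac{4\nu}9-\frac12+\frac2{3(1+\nu)}\Big).$$
Both brackets lie in $[0,\frac5{18}]$. As $t^2\le\frac12$, we get $R_1\le t^2/8$.

If $\nu\le t$, then $m_0=\frac29\big(\frac{3-2\nu}t-1\big)$, $m=\frac12(\nu+t)-m_0$ and
$$n=(\nu+t)\big(\tfrac23-\rho(\nu+\tfrac12)\big)-\tfrac29-\nu t\big(\tfrac49-m_0\big).$$
On $[0,1/\sqrt2]$, the functions $\nu+t$ and $\nu t$ increase with $\nu$, and $b_0$ decreases. The only critical point of $\rho(\nu+\frac12)$ is $\frac{\sqrt3-1}2$, and that of $m_0$ is $\frac23$. Inserting the extreme values of these functions on three subintervals, we obtain the following bounds.
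$$\begin{array}{c|c|c|c|c|c|c|c}
\nu & n & m & b_0\le & |b_1|\le & |b_2|\le & R_1\le & R_0\ge\\ \hline
{[0,\frac14]} & [-.16,-.01] & [.05,.26] & .5 & .26 & .13 & .16 & .17\\[2pt]
{[\frac14,\frac12]} & [-.20,-.12] & [.25,.40] & .36 & .2 & .17 & .13 & .14\\[2pt]
{[\frac12,\frac1{\sqrt2}]} & [-.19,-.05] & [.39,.44] & .2 & .2 & .17 & .099 & .101
\end{array}$$
In each row $R_1<R_0$.
\end{proof}

\end{document}
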